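\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fD}{\mathfrak D}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\GL}{GL}
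\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator*{\colim}{colim}

\title{Linear local models for analytic stacks and groups\\ over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study whether a smooth analytic Artin stack over a non-archimedean local field has linear local models.
First, we prove a $p$-adic slice theorem. Near a point with semisimple isotropy Lie algebra, the stack is \'etale-locally the quotient of a lattice by a linear action of a compact group, and no other Lie algebra has this property. Averaging is replaced by a Whitehead lemma with polynomial $p$-adic bounds.
Next, we construct a compact $p$-adic Lie groupoid with a reductive isotropy Lie algebra whose stack is not locally a quotient by any $p$-adic Lie group, even as a light condensed anima.
Finally, in characteristic $p$ we construct a finitely generated analytic pro-$p$ group which is not linear over any commutative ring. This gives a negative answer to the linearity question of Lubotzky and Shalev.
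\end{abstract}

\tableofcontents

\section{Introduction}

Let $F$ be a non-archimedean local field and let
\[
L:\mathrm{Sh}(\mathrm{Man}_F)\longrightarrow \mathrm{CondAn}^{\mathrm{light}}
\]
be the colimit-preserving functor which forgets the analytic structure of a manifold \cite{Clausen}.
Kaminski \cite{Kaminski} proved Clausen's conjecture that, for a smooth $p$-adic analytic Artin stack $X$, the object $L(X)$ is \'etale-locally a light profinite anima.
This extends to stacks the fact that a $p$-adic Lie group has a profinite open subgroup.

By Ado's theorem, that open subgroup can be taken to be a group of matrices.
The local structure theorems of other geometries also produce linear models. An algebraic stack with affine stabilizers looks like $[N/G]$ near a smooth point with linearly reductive stabilizer $G$ and normal representation $N$ \cite{AHR}, and so does the stack of a proper real Lie groupoid \cite{Zung06}.
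We ask whether the profinite local models of an $F$-analytic stack can be replaced by linear ones.

\begin{mainthm}[Theorem \ref{thm:slice} and Proposition \ref{prop:converse} in the text]\label{A}
Let $F$ be a finite extension of $\Q_p$ and let $\fg$ be a finite-dimensional Lie algebra over $F$. The following are equivalent.
\begin{enumerate}
\item $\fg$ is semisimple.
\item Every smooth $F$-analytic Artin stack $X$ is linearizable at every point $x$ with isotropy Lie algebra $\fg$.
\end{enumerate}
In that case $x$ has an \'etale neighborhood $[N_0/S]\to X$, where $S\subseteq \Aut(x)$ is a compact open subgroup and $N_0$ is an $S$-stable lattice in the normal representation.
\end{mainthm}

Linearizability is meant in the analytic sense of Definition \ref{def:linearizable}.
The proof applies at every point of every stack: for each semisimple subalgebra $\fs\subseteq\fg$, it gives a chart $[N_0/S]\to X$ with $\mathrm{Lie}(S)=\fs$.

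At a general point one could still hope that $L(X)$ is locally the quotient of some space by some $p$-adic Lie group. This is false, already for reductive $\fg$.

\begin{mainthm}[Theorem \ref{thm:reductive} in the text]\label{B}
Let $F$ be a finite extension of $\Q_p$. There is a smooth $F$-analytic Artin stack $X$, presented by a compact Hausdorff groupoid, with a point $x$ of isotropy Lie algebra $\mathfrak{sl}_2\oplus F^2$ and the following property. No \'etale neighborhood of $x$ in $L(X)$ has the form $[Z/H]$ with $Z$ a light condensed set and $H$ a $p$-adic Lie group.
\end{mainthm}

In characteristic $p$, linearity fails for the classifying stack of a single group.
The question whether analytic pro-$p$ groups over a pro-$p$ domain $\Lambda$ are linear goes back to Lubotzky and Shalev \cite{LS}; see \cite[Chapter 13]{DDMS} for the general theory.
In characteristic zero the answer is positive. It is due to Camina and du Sautoy for $\Z_p[[t]]$-perfect groups \cite{CdS}, to Jaikin-Zapirain for finitely generated groups \cite{Jaikin}, and to Casals-Ruiz and Zozaya in general \cite{CRZ}.
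To our knowledge the case of characteristic $p$ was open.

\begin{mainthm}[Theorem \ref{thm:nonlinear} in the text]\label{C}
Let $\Lambda$ be a pro-$p$ domain of characteristic $p$, for instance $\mathbb F_q[[t]]$. There is a $\Lambda$-perfect, hence topologically finitely generated, $\Lambda$-standard group $G$ such that no subgroup of finite index in $G$ embeds in $\GL_d(R)$, for any $d$ and any commutative ring $R$.
\end{mainthm}

No continuity is required of the embedding. The arguments fall into three parts.

\smallskip\noindent
\textbf{Step 1: A substitute for averaging.}
The formal version of Theorem \ref{A} follows from Whitehead's lemmas \cite{Weinstein}, so the problem is convergence.
Over $\mathbb R$ and $\mathbb C$, convergence was proved by Kushnirenko and by Guillemin--Sternberg for actions \cite{Kush,GS}, by Conn for Poisson structures \cite{Conn}, and by Zung for Lie algebroids \cite{Zung03}.
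These proofs use a compact real form.
An infinite compact $p$-adic Lie group has no bounded $p$-adic valued Haar measure, and we use the extremal projector of \cite{AST} instead.

\begin{mainthm}[Theorem \ref{thm:whitehead} in the text]\label{D}
Let $\fs$ be a semisimple Lie algebra over a finite extension of $\Q_p$. There are constants $C,\kappa$ such that, for every representation of height at most $n$ normed by a good lattice, every cocycle $c$ of degree $1$ or $2$ has a primitive $b$ with $|b|\le Cn^{\kappa}|c|$.
\end{mainthm}

\noindent
\textbf{Step 2: Newton iteration and integration.}
We run the iteration of Conn and Zung, which doubles the order of approximation at each stage.
A bound exponential in $n$ would shrink the radius of convergence to zero, while a polynomial bound keeps it positive.
This gives a convergent Levi decomposition of the Lie algebroid, which we integrate to the groupoid. It also gives the $p$-adic form of Conn's theorem (Corollary \ref{cor:conn}).

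\smallskip\noindent
\textbf{Step 3: Twisting by central elements.}
For Theorem \ref{B}, we twist the conjugation groupoid of a congruence subgroup of $\SL_2$, so that the tautological automorphism of each object becomes the center of a Heisenberg group.
For Theorem \ref{C}, we glue two algebraic groups along their centers by an additive power series which preserves $\Fp[t]$.

\smallskip\noindent
\textbf{Organization.}
Section 2 fixes terminology and states the results we quote.
Section 3 contains the estimates, the Levi decomposition, and a lemma on \'etale neighborhoods.
Theorems \ref{A}, \ref{B} and \ref{C} are proved in Section 4.

\section{Background}

The material in this section is standard or quoted.
We write $\cO$ for the ring of integers of $F$. In characteristic zero we normalize $|p|=1/p$. Then $|k|\ge 1/k$ for every integer $k\geq1$, and Kummer's theorem gives
\begin{equation}\label{eq:kummer}
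\Bigl|\binom{a}{k}\Bigr|\ge \frac1a\qquad(a\geq 1,\ 0\le k\le a).
\end{equation}

\subsection{Stacks, Lie algebroids and slices}

Following \cite[Definition 5.11]{Clausen}, a \emph{smooth Artin stack} is a sheaf $X$ on $F$-analytic manifolds which admits a surjective representable submersion $M\to X$ from a manifold.
Then $\cG=M\times_XM\rightrightarrows M$ is a Lie groupoid, and $L(X)$ is the realization $|\cG|$ of its nerve.
The product $\gamma\delta$ is defined when $s(\gamma)=t(\delta)$.
If a group $S$ acts on $M$ on the right, then $M\rtimes S$ is the groupoid with $t(m,g)=m$ and $s(m,g)=mg$, and $[M/S]$ is its stack.

The \emph{Lie algebroid} of $\cG$ is the vector bundle $A=\ker(dt)|_M$, with \emph{anchor} $\rho=ds:A\to TM$.
A section $a$ of $A$ extends to a left-invariant vector field $\tilde a$ on $\cG$. This defines a Lie bracket on sections, which is preserved by $\rho$ and satisfies
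\[
[a,fb]=f[a,b]+(\rho(a)f)\,b .
\]
At a point $x$, the kernel of $\rho_x$ is the \emph{isotropy Lie algebra} $\fg=\mathrm{Lie}\Aut(x)$. Its cokernel is the \emph{normal representation} $N$.

\begin{definition}
A \emph{slice} at $x$ is a representable submersion $\Sigma\to X$ from a manifold, with a point $0\in\Sigma$ over $x$ at which the anchor of $\Sigma\times_X\Sigma$ vanishes.
\end{definition}

For a slice we have $A_0=\fg$ and $T_0\Sigma=N$.

\begin{lemma}\label{lem:slice}
Slices at $x$ exist, and the germs at $0$ of any two are isomorphic over $X$.
\end{lemma}

\begin{proof}
Choose a submanifold $\Sigma\subseteq M$ through $x$ with $T_x\Sigma\oplus\operatorname{im}\rho_x=T_xM$. Shrink it so that $T_y\Sigma+\operatorname{im}\rho_y=T_yM$ for all $y\in \Sigma$.
For an arrow $\gamma$ with target $y$, translation gives $dt(\ker ds_\gamma)=\operatorname{im}\rho_y$.
Hence $s:t^{-1}(\Sigma)\to M$ is a submersion. This is the base change of $\Sigma\to X$ to $M$, so $\Sigma\to X$ is a representable submersion.
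Its anchor at $x$ takes values in $T_x\Sigma\cap\operatorname{im}\rho_x=0$.

If $\Sigma'$ is another slice, both projections of $\Sigma\times_X\Sigma'$ are submersions.
Since both anchors vanish, their differentials have the same kernel at a point over $(0,0)$.
A local section of the first projection, followed by the second, is therefore a local isomorphism.
\end{proof}

\begin{definition}\label{def:linearizable}
The stack $X$ is \emph{linearizable at $x$} if there are a lattice $N_0\subseteq N$, a slice $N_0\to X$ centered at the origin, and a compact Lie group $S$ acting linearly on $N_0$, such that $N_0\rtimes S$ is isomorphic to an open subgroupoid of $N_0\times_XN_0$ by an analytic functor which is the identity on objects.
\end{definition}

\subsection{\'Etale maps}

We use two properties of \'etale maps of light condensed anima.

\begin{enumerate}
\item[(E1)] If $Y\to Y'$ is \'etale and $(T_n)$ is a tower of light profinite sets over $Y'$, then
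\[
\colim_n\Map_{Y'}(T_n,Y)\simeq \Map_{Y'}(\varprojlim_n T_n,Y).
\]
This is the definition \cite[Theorem 4.15 and Definition 4.16]{Clausen}.
\item[(E2)] Suppose $F$ is finite over $\Q_p$. If $\Sigma\to X$ is a representable submersion from a manifold and $\mathcal H\subseteq\Sigma\times_X\Sigma$ is an open subgroupoid, then $|\mathcal H|\to L(X)$ is \'etale. See \cite[\S3.4]{Kaminski} for wide subgroupoids and \cite[\S4]{Kaminski} for the passage to an open substack.
\end{enumerate}

\begin{definition}
Let $H$ be a topological group. We say that $X$ is \emph{locally a quotient by $H$ at $x$} if there are a light condensed set $Z$ with an action of $H$ and an \'etale map $[Z/H]\to L(X)$ through which $x$ factors.
\end{definition}

\subsection{Admissible lattices and the extremal projector}

Let $\fs'$ be a split semisimple Lie algebra over a finite extension $F'$ of $\Q_p$, with ring of integers $\cO'$.
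Fix a Chevalley basis $e_\alpha,h_i$. Thus $[e_\alpha,e_{-\alpha}]=h_\alpha$ is the coroot, and the $h_i$ are the simple coroots.
Put $e_\alpha^{(k)}=e_\alpha^k/k!$. All representations are finite-dimensional.

An $\cO'$-lattice in a representation is \emph{admissible} if it is stable under all $e_\alpha^{(k)}$.
Any basis generates an admissible lattice under these operators, and an admissible lattice is the direct sum of its weight components \cite[\S\S26--27]{Humphreys}.
The span of the Chevalley basis is admissible. Admissibility passes to tensor products, to duals, and to images in quotient representations, hence to symmetric powers.

For $n\ge1$, a representation has \emph{height at most $n$} if $-n\le\mu(h_\alpha)\le n$ for all of its weights $\mu$ and all roots $\alpha$. In that case $e_\alpha^k$ acts by zero for $k>n$.

For a positive root $\alpha$, let $m_\alpha\in\Z_{\geq 1}$ be the value at $h_\alpha$ of half the sum of the positive roots.
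The extremal projector is an ordered product of the series
\[
\sum_{k\ge0}e_{-\alpha}^ke_\alpha^k\,\frac{(-1)^k}{k!\,(h_\alpha+m_\alpha+1)\cdots(h_\alpha+m_\alpha+k)} .
\]
We only need it in weight zero, where no denominator vanishes.

\begin{theorem}[{\cite{AST}; see also \cite[\S9.1]{Molev}}]\label{thm:AST}
There is an ordering $\beta_1,\dots,\beta_l$ of the positive roots with the following property. On the zero weight space of any representation, put
\[
P_\alpha=\sum_{k\ge0}(-1)^k\binom{m_\alpha+k}{k}^{-1}e_{-\alpha}^{(k)}e_\alpha^{(k)} .
\]
Then the image of $P_{\beta_1}\cdots P_{\beta_l}$ is killed by $e_\alpha$ for every positive root $\alpha$, and hence consists of $\fs'$-invariant vectors.
\end{theorem}

\subsection{Standard groups}

A \emph{pro-$p$ domain} is a complete Noetherian local domain $(\Lambda,\fm)$ which is not a field and has finite residue field of characteristic $p$.
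A \emph{$\Lambda$-standard group} of dimension $d$ is the set of $d$-tuples of elements of $\fm$, with multiplication given by a formal group law over $\Lambda$. It is a pro-$p$ group, and for $\Lambda=\cO$ it is a compact $F$-analytic group.

The group is \emph{$\Lambda$-perfect} if the Lie algebra $\mathfrak l$ of the group law modulo $\fm$ is perfect \cite{LS}.
Such a group is topologically finitely generated, because the graded Lie ring $\bigoplus_{n\ge1}\mathfrak l\otimes\fm^n/\fm^{n+1}$ of its congruence filtration is generated by its finite component of degree one.

\section{Preparatory Theorems}

In Sections 3.1--3.3, the field $F$ is finite over $\Q_p$ and $\fs$ is a semisimple Lie algebra over $F$.

\subsection{A Whitehead lemma with polynomial bounds}

Changing the norm on a vector space changes the norms on its symmetric powers exponentially, so the choice of lattices matters. We first make this choice compatible with descent to $F$.

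\begin{lemma}\label{lem:galois}
There are a finite Galois extension $F'/F$ and a Chevalley basis of $\fs'=\fs\otimes F'$ such that $\mathrm{Gal}(F'/F)$ permutes the modules $\cO'e_\alpha$.
\end{lemma}

\begin{proof}
Choose a Cartan subalgebra of $\fs$, a finite Galois extension $F_1$ splitting it, and a Chevalley basis over $F_1$. Let $\Gamma$ be the Galois group.
For $\tau\in\Gamma$, the vectors $\tau(e_{\tau^{-1}\alpha})$ are again the root vectors of a Chevalley basis. Comparing structure constants gives
\[
\tau(e_{\tau^{-1}\alpha})=\pm\chi_\tau(\alpha)e_\alpha
\]
for a homomorphism $\chi_\tau$ from the root lattice to $F_1^\times$.
Over a larger Galois extension $F'$, choose a character $\chi$ of the root lattice with $\chi^{\#\Gamma}=\prod_\tau\chi_\tau$.
The vectors $e'_\alpha=\chi(\alpha)e_\alpha$ belong to a Chevalley basis.

In any norm on the root space of $\alpha$, the size of $e'_\alpha$ is the geometric mean of the sizes of the vectors $\tau(e_{\tau^{-1}\alpha})$.
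An element $\theta\in\mathrm{Gal}(F'/F)$ carries this family of vectors to the corresponding family for $\theta\alpha$.
Hence $\theta(e'_\alpha)$ is a unit multiple of $e'_{\theta\alpha}$.
\end{proof}

Fix such an $F'$ and such a basis. A \emph{good lattice} for a representation $V$ of $\fs$ over $F$ is a Galois-stable admissible lattice in $V\otimes F'$.
By the lemma, the admissible lattice generated by an $F$-basis of $V$ is good, and so is the span of the Chevalley basis.

A lattice defines a norm, of which it is the unit ball.
The norm of a Chevalley--Eilenberg cochain is the maximum of the norms of its values on the Chevalley basis. Thus $|dc|\le|c|$.

The main estimate says that an almost invariant vector is close to an invariant one.

\begin{lemma}\label{lem:gap}
There are constants $C_0,\kappa$ with the following property. Let $V$ be a representation of $\fs'$ of height at most $n$, normed by an admissible lattice. For every $v\in V$ there is an invariant vector $v^\circ$ with
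\[
|v-v^\circ|\le C_0n^\kappa|dv|.
\]
\end{lemma}

\begin{proof}
Write $v=\sum_\mu v_\mu$ in weight components. The weight projections have norm at most $1$.
If $\mu\ne0$, some $\mu(h_i)$ is a nonzero integer in $[-n,n]$, so $|v_\mu|\le n|h_iv|$.
Hence the component $w$ of weight zero satisfies
\[
|v-w|\le n|dv|,\qquad |e_\alpha w|\le|e_\alpha v|\le|dv| .
\]

Let $m$ be an upper bound for the $m_\alpha$. Only terms with $k\le n$ contribute to $P_\alpha$, so $\|P_\alpha\|\le n+m$ by \eqref{eq:kummer}.
For $1\le k\le n$ we have $e_\alpha^{(k)}w=k^{-1}e_\alpha^{(k-1)}e_\alpha w$, which has norm at most $n|dv|$.
Therefore
\[
|w-P_\alpha w|\le n(n+m)|dv| .
\]
By Theorem \ref{thm:AST}, the vector $v^\circ=P_{\beta_1}\cdots P_{\beta_l}w$ is invariant. Since
\[
w-v^\circ=\sum_{i=1}^lP_{\beta_1}\cdots P_{\beta_{i-1}}(w-P_{\beta_i}w),
\]
we obtain $|v-v^\circ|\le n(n+m)^l|dv|$.
\end{proof}

Because the lemma is uniform in the lattice, it also controls cocycles of degree two.

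\begin{theorem}\label{thm:whitehead}
There are constants $C,\kappa$ with the following property. Let $V$ be a representation of $\fs$ over $F$ of height at most $n$, normed by a good lattice. Every cocycle $c$ of degree $1$ or $2$ with values in $V$ equals $db$ for a cochain $b$ over $F$ with
\[
|b|\le Cn^\kappa|c| .
\]
\end{theorem}

\begin{proof}
It suffices to find $b$ over $F'$. Indeed, fix $\lambda\in F'$ of trace $1$. Then $\sum_{\theta\in\mathrm{Gal}(F'/F)}\theta(\lambda b)$ is a primitive over $F$ of norm at most $|\lambda||b|$.
So we extend scalars to $F'$. By Whitehead's lemmas, $c$ has some primitive.

In degree $1$, write $c=dv$ and take $b=v-v^\circ$.

In degree $2$, write $c=db'$. Consider the representation
\[
Q=\Hom(\fs',V)/dV,
\]
normed by the image of the unit ball of $\Hom(\fs',V)$. This lattice is admissible, and $Q$ has height at most $n+3$.
For $\xi\in\fs'$, Cartan's formula reads
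\[
\xi\cdot b'=c(\xi,-)+d\bigl(b'(\xi)\bigr).
\]
Hence the class $q\in Q$ of $b'$ satisfies $|dq|\le|c|$.
By Lemma \ref{lem:gap} there is an invariant $q^\circ\in Q$ with $|q-q^\circ|\le C_0(n+3)^\kappa|c|$.

Lift $q-q^\circ$ to a cochain $b_1$ of the same norm. Using complete reducibility, lift $q^\circ$ to an invariant cochain $b_0$.
Then $c=db_0+db_1$, so $|db_0|\le\max(|c|,|b_1|)$.
Invariance of $b_0$ gives $db_0(\xi,\eta)=b_0([\xi,\eta])$.
Since $\fs'=[\fs',\fs']$, it follows that $|b_0|\le C_1|db_0|$, where $C_1$ depends only on the Chevalley basis.
The primitive $b=b_0+b_1$ satisfies the required bound.
\end{proof}

\subsection{Newton iteration}

We state the iteration abstractly, so that it applies both to Lie algebroids and to Poisson structures.
Let $\fD=\prod_{n\ge0}\fD_n$ be a graded Lie algebra over $F$ and let $\fA=\prod_{n\ge0}\fA_n$ be a graded $\fD$-module, both with finite-dimensional components.
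An element has \emph{order at least $m$} if its components of degree less than $m$ vanish. We write $a\equiv_m b$ if $a-b$ has order at least $m$.

Let $\ell:\fs\to\fD_0$ be a Lie homomorphism, and assume the following.
\begin{enumerate}
\item[(N1)] The $\fs$-modules $\fA_n$ and $\fD_n$ have height $O(n+1)$. They carry good lattices which are preserved by the bracket of $\fD$ and by its action on $\fA$. We put $|a|_r=\sup_n|a_n|r^n\in[0,\infty]$.
\item[(N2)] There is a linear map $\ad:\fA\to\fD$ which does not decrease the order, such that $[a,b]:=\ad(a)b$ is a Lie bracket on $\fA$ and $\ad$ is a Lie homomorphism. There are $M\ge1$ and $r_0>0$ such that $|\ad a|_r\le M|a|_r$ for all $a\in\fA\otimes F'$ and all $r\le r_0$.
\item[(N3)] There is a linear map $\sigma_0:\fs\to\fA_0$ with $|\sigma_0|\le1$ such that $[\sigma_0\xi,\sigma_0\eta]\equiv_1\sigma_0[\xi,\eta]$ and $\ad(\sigma_0\xi)\equiv_1\ell_\xi$.
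\end{enumerate}

If $Y\in\fD$ has positive order, then $e^Y$ acts on $\fA$, and on $\fD$ through the adjoint action.
If $|Y|_r\le p^{-2}$, these actions are isometries for $|\cdot|_{r'}$ whenever $r'\le r$, since $|k!|\ge p^{-k}$.

\begin{proposition}\label{prop:newton}
There are $r>0$, a Lie homomorphism $\sigma:\fs\to\fA$, and elements $Y_j\in\fD$ of order at least $2^j$, such that
\[
\sigma\equiv_1\sigma_0,\qquad|\sigma|_r\le1,\qquad|Y_j|_r\le p^{-2},
\]
and $u=\lim_je^{Y_j}\cdots e^{Y_0}$ carries $\ad(\sigma\xi)$ to $\ell_\xi$ for every $\xi\in\fs$.
\end{proposition}

\begin{proof}
We construct radii $r_j$, maps $\ad_j$ satisfying (N2) with constant $M$ for $r\le r_j$, and linear maps $\sigma_j:\fs\to\fA$ with $|\sigma_j|_{r_j}\le1$, such that for $m=2^j$
\begin{equation}\label{eq:stage}
[\sigma_j\xi,\sigma_j\eta]_j\equiv_m\sigma_j[\xi,\eta],\qquad \ad_j(\sigma_j\xi)\equiv_m\ell_\xi .
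\end{equation}
Here $[a,b]_j=\ad_j(a)b$. For $j=0$ we take the given data.

Suppose stage $j$ has been reached.
By (N1) and Theorem \ref{thm:whitehead}, cocycles with values in $\fA_n$ or $\fD_n$, for $n<2m$, have primitives larger by a factor of at most $K_j=C'm^\kappa$. The constant $C'\ge1$ does not depend on $j$.

\smallskip\noindent
\textbf{Step 1: Correct the homomorphism.}
The cochain
\[
c(\xi,\eta)=[\sigma_j\xi,\sigma_j\eta]_j-\sigma_j[\xi,\eta]
\]
has order at least $m$, and $|c|_{r_j}\le M$.
The Jacobi identities in $\fA$ and $\fs$ give
\[
\sum_{\mathrm{cyclic}}\bigl([\sigma_j\xi,c(\eta,\zeta)]_j+c(\xi,[\eta,\zeta])\bigr)=0 .
\]
By the second congruence in \eqref{eq:stage}, this implies $dc\equiv_{2m}0$.
Solving in each degree $n\in[m,2m)$, we find $b:\fs\to\fA$ of order at least $m$ with $db\equiv_{2m}c$ and $|b|_{r_j}\le K_jM$.
Put $\sigma'=\sigma_j-b$. Then
\begin{equation}\label{eq:hom}
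[\sigma'\xi,\sigma'\eta]_j-\sigma'[\xi,\eta]\equiv_{2m}c(\xi,\eta)-db(\xi,\eta)\equiv_{2m}0 .
\end{equation}

\smallskip\noindent
\textbf{Step 2: Linearize the action.}
The cochain $a(\xi)=\ad_j(\sigma'\xi)-\ell_\xi$ has order at least $m$, and $|a|_{r_j}\le K_jM^2$.
Applying $\ad_j$ to \eqref{eq:hom} gives $da\equiv_{2m}0$.
So there is $Y_j\in\fD$ of order at least $m$ with
\[
[\ell_\xi,Y_j]\equiv_{2m}a(\xi),\qquad |Y_j|_{r_j}\le K_j^2M^2 .
\]
It follows that
\[
e^{Y_j}\bigl(\ad_j(\sigma'\xi)\bigr)\equiv_{2m}\ell_\xi+a(\xi)+[Y_j,\ell_\xi]\equiv_{2m}\ell_\xi .
\]
Hence $\sigma_{j+1}=e^{Y_j}\sigma'$ and $\ad_{j+1}=e^{Y_j}\circ\ad_j\circ\, e^{-Y_j}$ satisfy \eqref{eq:stage} with $2m$ in place of $m$.

\smallskip\noindent
\textbf{Step 3: Shrink the radius.}
Put
\[
r_{j+1}=r_j\,(p^2K_j^2M^2)^{-1/m}.
\]
Since $b$ and $Y_j$ have order at least $m$, both have norm at most $p^{-2}$ at radius $r_{j+1}$.
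Thus $e^{\pm Y_j}$ are isometries at all radii $r\le r_{j+1}$. The required bounds on $\ad_{j+1}$ and $\sigma_{j+1}$ follow.

\smallskip\noindent
\textbf{Conclusion.}
As $\log K_j=O(j+1)$, the series $\sum_j2^{-j}\log(p^2K_j^2M^2)$ converges. Hence $r=\lim r_j$ is positive.

Put $u_j=e^{Y_{j-1}}\cdots e^{Y_0}$. Then $u_{j+1}^{-1}\sigma_{j+1}\equiv_{2^j}u_j^{-1}\sigma_j$.
So the maps $u_j^{-1}\sigma_j$ stabilize in each degree to a map $\sigma\equiv_1\sigma_0$, and $|\sigma|_r\le1$.
Transporting \eqref{eq:stage} by $u_j^{-1}$ and letting $j\to\infty$ shows that $\sigma$ is a Lie homomorphism and that $u(\ad(\sigma\xi))=\ell_\xi$.
\end{proof}

\subsection{Convergent Levi decomposition}

We now apply the iteration to the Lie algebroid of a slice.

\begin{theorem}\label{thm:levi}
Let $A$ be a germ of an $F$-analytic Lie algebroid at the origin of a vector space $N$, whose anchor vanishes at the origin. Suppose $\fs$ is a subalgebra of $\fg=A_0$.
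Then there is a Lie homomorphism $\sigma$ from $\fs$ to germs of analytic sections of $A$ with $(\sigma\xi)(0)=\xi$. Moreover, there is an analytic change of coordinates, tangent to the identity, which makes all the vector fields $\rho(\sigma\xi)$ linear.
\end{theorem}

\begin{proof}
Trivialize $A$ as $N\times\fg$, and put
\[
\fA_n=\Sym^nN^*\otimes\fg,\qquad \fD_n=(\Sym^{n+1}N^*\otimes N)\oplus(\Sym^nN^*\otimes\End\fg).
\]
Thus $\fA$ is the space of formal sections. An element of $\fD$ is the sum of a formal vector field vanishing at $0$ and a matrix of formal functions, and acts on $\fA$ as a differential operator.

Let $\ad(a)$ be the operator $[a,-]$, with vector field part $\rho(a)$. Let $\sigma_0\xi$ be the constant section $\xi$, and let $\ell_\xi$ be the component of degree zero of $\ad(\sigma_0\xi)$.
Then $\ell$ defines a representation of $\fs$ on $N^*$ and the adjoint representation on $\fg$. It acts on $\fA_n$ and $\fD_n$ by the resulting tensor representations.

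Choose good lattices for $N^*$ and $\fg$, the latter containing the Chevalley basis of $\fs'$. The induced lattices satisfy (N1), and (N3) holds.
Let $\epsilon_i$ be a basis of the lattice in $\fg\otimes F'$. For $a=\sum f_i\epsilon_i$ we have
\[
\rho(a)=\sum_if_i\rho(\epsilon_i),\qquad [a,\epsilon_k]=\sum_i\bigl(f_i[\epsilon_i,\epsilon_k]-(\rho(\epsilon_k)f_i)\epsilon_i\bigr).
\]
The vector fields $\rho(\epsilon_i)$ vanish at the origin, so they lie in $\fD\otimes F'$.
By analyticity, they and the sections $[\epsilon_i,\epsilon_k]$ have norm at most some $M\geq 1$ at some radius $r_0$. This gives (N2).

Apply Proposition \ref{prop:newton}. The sections $\sigma\xi$ converge, because $|\sigma|_r\leq 1$.
The vector field parts of the $Y_j$ make $u$ act on formal functions by a ring automorphism which is tangent to the identity and isometric for $|\cdot|_r$.
If $x_i$ are linear coordinates on $N$, the series $y_i=u^{-1}(x_i)$ therefore converge. They are coordinates by the inverse function theorem.
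Finally, $\rho(\sigma\xi)y_i=u^{-1}(\ell_\xi x_i)$ is a linear combination of the $y_k$.
\end{proof}

The same iteration proves the $p$-adic analogue of the main theorem of \cite{Conn}.

\begin{corollary}\label{cor:conn}
An $F$-analytic Poisson structure which vanishes at a point, and whose linear part there is a semisimple Lie algebra, is linear in suitable analytic coordinates.
\end{corollary}

\begin{proof}
Identify a neighborhood of the point with a neighborhood of $0$ in $N=\fs^*$.
Take $\fA_n=\Sym^{n+1}N^*$ and $\fD_n=\Sym^{n+1}N^*\otimes N$, with lattices induced by the Chevalley basis. Put $\ad(f)=\{f,-\}$ and $\sigma_0=\mathrm{id}$, and define $\ell$ as above.
The formula $\{f,x_k\}=\sum_i\partial_if\,\{x_i,x_k\}$ gives (N2).
The values of $\sigma$ on a basis of $\fs$ are the required coordinates.
\end{proof}

\subsection{\'Etale neighborhoods and small subgroupoids}

Here $F$ may have any characteristic. The next lemma reduces statements about arbitrary \'etale neighborhoods to statements about explicit subgroupoids.

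\begin{lemma}\label{lem:lift}
Let $\cG$ be a Lie groupoid presenting $X$. Let $\cG_n$ be a decreasing sequence of light profinite subgroupoids whose intersection is the identity arrow of $x$.
If $X$ is locally a quotient by $H$ at $x$, then for some $n$ there is a map $|\cG_n|\to BH$ which is injective on the automorphism group of every point.
\end{lemma}

\begin{proof}
Let $Y=[Z/H]\to L(X)$ be the given \'etale map.
In each simplicial degree $k$, the nerves $\cG_{n,k}$ form a tower of light profinite sets whose limit is a point. By (E1),
\[
\colim_n\Map_{L(X)}(\cG_{n,k},Y)\simeq\Map_{L(X)}(*,Y).
\]
These mapping spaces are $1$-truncated, so totalization over $k$ commutes with the filtered colimit. Hence
\[
\colim_n\Map_{L(X)}(|\cG_n|,Y)\simeq\Map_{L(X)}(*,Y)\neq\varnothing .
\]
Choose a lift $|\cG_n|\to Y$. It is injective on automorphism groups because its composite with $Y\to L(X)$ is.
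The map $Y\to BH$ is injective on automorphism groups because its fiber $Z$ is $0$-truncated.
\end{proof}

\section{Proofs of the Main Theorems}

\subsection{The slice theorem}

Let $F$ be finite over $\Q_p$. It remains to integrate Theorem \ref{thm:levi}.

\begin{theorem}\label{thm:slice}
Let $x$ be a point of a smooth $F$-analytic Artin stack $X$, and let $\fs$ be a semisimple subalgebra of its isotropy Lie algebra $\fg$.
There are a lattice $N_0\subseteq N$, a slice $N_0\to X$ at $x$, a compact Lie group $S$ with Lie algebra $\fs$ acting linearly on $N_0$, and an analytic functor
\[
\Phi:N_0\rtimes S\longrightarrow N_0\times_XN_0
\]
which is the identity on objects and an injective immersion on arrows, and which induces the inclusion $\fs\subseteq\fg$ at the origin.

If $\fs=\fg$, then $\Phi$ is an open embedding. Thus $X$ is linearizable at $x$, and $L([N_0/S])\to L(X)$ is \'etale.
\end{theorem}

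\begin{proof}
Choose a slice $\Sigma$ and put $\cG=\Sigma\times_X\Sigma$. Apply Theorem \ref{thm:levi} to its Lie algebroid, and use the new coordinates to view $\Sigma$ as a neighborhood of $0$ in $N$.
The left-invariant vector fields $\widetilde{\sigma\xi}$ define an action of $\fs$ on a neighborhood of the unit $1_0$ in $\cG$.

In characteristic zero, an analytic action of a Lie algebra integrates to a germ of an analytic right action of a Lie group $S$ with that Lie algebra \cite[Chapter III, \S4, no.~7]{Bourbaki}. The action is determined by
\[
f(\gamma\cdot\exp\xi)=\sum_{k\ge0}\frac1{k!}\bigl((\widetilde{\sigma\xi})^kf\bigr)(\gamma).
\]
In particular, a germ of a map which intertwines two infinitesimal actions is equivariant.

We apply this to the target, source and multiplication maps.
The field $\widetilde{\sigma\xi}$ is tangent to the fibers of $t$, projects under $s$ to the linear field $\rho(\sigma\xi)$, and is left-invariant.
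So for $\gamma,\delta$ near $1_0$ and $g$ near $1$,
\[
t(\gamma\cdot g)=t(\gamma),\qquad s(\gamma\cdot g)=s(\gamma)g,\qquad(\gamma\delta)\cdot g=\gamma(\delta\cdot g),
\]
where $S$ acts linearly on $N$.
Put $\Phi(v,g)=1_v\cdot g$. This arrow has target $v$ and source $vg$, and
\[
\Phi(v,g)\,\Phi(vg,g')=\Phi(v,g)\cdot g'=\Phi(v,gg').
\]
The differential of $\Phi$ at $(0,1)$ is the inclusion $N\oplus\fs\to N\oplus\fg$.

Replace $S$ by a small compact open subgroup and choose a small $S$-stable lattice $N_0$.
Then the identities above hold on all of $N_0\rtimes S$, and $\Phi$ is an injective immersion.
If $\fs=\fg$, then $\Phi$ is open by the inverse function theorem, and (E2) gives the last assertion.
\end{proof}

The following converse completes the proof of Theorem \ref{A}.

\begin{proposition}\label{prop:converse}
If $\fg$ is not semisimple, some smooth Artin stack is not linearizable at a point with isotropy Lie algebra $\fg$.
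\end{proposition}

\begin{proof}
There is a representation $V$ with $H^1(\fg,V)\ne0$. Otherwise $\fg$ would be perfect and all of its representations would be completely reducible, so it would be semisimple.

Choose a cocycle $c$ with nonzero class. Integrate $V$ and $c$ to a representation and a cocycle $\tilde c$ of a small compact group $G$ with Lie algebra $\fg$.
Let $G$ act on $\Sigma=V\times F$ by
\[
g*(v,w)=(gv+w^2\tilde c(g),\,w).
\]
Then $\Sigma$ is a slice of $[\Sigma/G]$ at the origin, with normal representation $V\oplus F$.

The isotropy at $(v,w)$ has dimension $\dim\fg$ exactly when $dv+w^2c=0$, that is, when $w=0$ and $v\in V^\fg$.
In the linear model the corresponding locus is $V^\fg\times F$.
These submanifolds have different dimensions. By Lemma \ref{lem:slice}, the stack is not linearizable.
\end{proof}

\subsection{A reductive point with no quotient neighborhood}

Let $F$ still be finite over $\Q_p$. For $n\ge2$ put $G_n=\SL_2(\cO)\cap(1+p^nM_2(\cO))$.
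For $u\in G_n$ and $a\in\cO$, the power $u^a=\exp(a\log u)$ lies in $G_n$ and is analytic in $(u,a)$.

Define a groupoid $\cG_n$ with object space $G_n$ as follows. An arrow is a tuple
\[
(u;g,a,b)\in G_n\times G_n\times p^n\cO\times p^n\cO,
\]
with target $u$ and source $g^{-1}ug$. The product is
\begin{equation}\label{eq:twist}
(u;g,a,b)\,(g^{-1}ug;g',a',b')=(u;\,u^{ab'}gg',\,a+a',\,b+b').
\end{equation}
Both bracketings of a triple product have group component $u^{ab'+ab''+a'b''}gg'g''$, so the product is associative.
The unit at $u$ is $(u;1,0,0)$, and the inverse of $(u;g,a,b)$ is $(g^{-1}ug;\,g^{-1}u^{ab},-a,-b)$.
The source and target maps are submersions, so $\cG_n$ is a compact Hausdorff Lie groupoid.

Let $X$ be the stack of $\cG_2$ and let $x$ be the object $u=1$. Its isotropy group is $G_2\times(p^2\cO)^2$, with Lie algebra $\mathfrak{sl}_2\oplus F^2$.

\begin{theorem}\label{thm:reductive}
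There is no $p$-adic Lie group $H$ such that $X$ is locally a quotient by $H$ at $x$.
\end{theorem}

\begin{proof}
Suppose there is one. Lemma \ref{lem:lift} gives a map $|\cG_n|\to BH$ which is injective on automorphism groups.

\smallskip\noindent
\textbf{Step 1: A continuous family of representations.}
Choose a surjection $\pi:T\to G_n$ from a light profinite set on which the resulting $H$-torsor becomes trivial.
A trivialization gives injective homomorphisms
\[
\theta_y:\Aut_{\cG_n}(\pi(y))\longrightarrow H\qquad(y\in T),
\]
which are jointly continuous in $y$ and in the arrow. We omit the object from the notation for automorphisms.

Let $w=\operatorname{diag}(1+p^2,(1+p^2)^{-1})$, and put $u_k=w^{p^k}$ for $k\ge n$.
Choose $y_k\in T$ over $u_k$. Along a subsequence, $y_k$ converges to a point $y$ over $1$. From now on $k$ runs through this subsequence.

By Ado's theorem, some open subgroup $H_0\subseteq H$ embeds continuously in $1+p^2M_d(\Z_p)$. We regard its elements as matrices.
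By joint continuity there is $m\ge n$ with the following property: $\theta_y$, and $\theta_{y_k}$ for all large $k$, send the automorphisms $(g,a,b)$ with $g\in G_m$ and $a,b\in p^m\cO$ into $H_0$.

\smallskip\noindent
\textbf{Step 2: The diagonal torus acts unipotently.}
For large $k$, consider the following automorphisms of $u_k$:
\[
\tau=(w^{p^m},0,0),\qquad\alpha=(1,p^m,0),\qquad\beta=(1,0,p^m).
\]
By \eqref{eq:twist}, $\tau$ commutes with $\alpha$ and $\beta$, and
\[
\alpha\beta\alpha^{-1}\beta^{-1}=(u_k^{p^{2m}},0,0)=\tau^{p^{k+m}} .
\]
Each generalized eigenspace of $\theta_{y_k}(\tau)$ over $\overline{\Q}_p$ is stable under $\theta_{y_k}(\alpha)$ and $\theta_{y_k}(\beta)$.
Taking determinants on it shows that the eigenvalue is a root of unity.
The eigenvalue is also congruent to $1$ modulo $p^2$, so it equals $1$.
Thus $(\theta_{y_k}(\tau)-1)^d=0$. Passing to the limit, $\theta_y(\tau)$ is unipotent.

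\smallskip\noindent
\textbf{Step 3: The contradiction.}
In the isotropy group of $x$, let
\[
\nu=\left(\begin{pmatrix}1&p^m\\0&1\end{pmatrix},0,0\right).
\]
Then $\tau\nu\tau^{-1}=\nu^\lambda$, where $\lambda=(1+p^2)^{2p^m}\neq1$.
Since $\theta_y$ is injective, $\log\theta_y(\nu)$ is nonzero. It is an eigenvector with eigenvalue $\lambda$ for conjugation by $\theta_y(\tau)$.
Conjugation by a unipotent matrix has only the eigenvalue $1$, which is a contradiction.
\end{proof}

Each isotropy group of $X$ is linear, so the obstruction lies in the way these groups vary.
A related phenomenon over $\mathbb R$ is Coppersmith's family of Lie algebras with no Hausdorff integration \cite{Coppersmith}. In the present example the groupoid exists and is compact Hausdorff.

\subsection{A non-linear analytic group in characteristic $p$}

We use a classical counting device. A finitely generated group with a large center can have uncountably many central quotients, as in the work of P.~Hall \cite{Hall}, but it has few linear quotients.
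Call a group \emph{linear} if it embeds in $\GL_d(R)$ for some $d$ and some commutative ring $R$.

\begin{lemma}\label{lem:count}
\begin{enumerate}
\item A finitely generated group $\Gamma$ has only countably many normal subgroups with linear quotient.
\item A group with a linear subgroup of finite index is linear.
\end{enumerate}
\end{lemma}

\begin{proof}
A homomorphism $\Gamma\to\GL_d(R)$ takes values in $\GL_d(R_0)$ for a finitely generated subring $R_0$.
By Hilbert's basis theorem there are only countably many such rings up to isomorphism. Each is countable, so there are only countably many homomorphisms $\Gamma\to\GL_d(R_0)$. This proves (1).
For (2), induce a faithful representation.
\end{proof}

We need uncountably many central quotients which remain analytic. They come from the Carlitz polynomials
\[
E_k(z)=\prod_{f\in\Fp[t],\ \deg f<k}(z-f)\qquad(k\ge1),
\]
where the product includes $f=0$. Each $E_k$ is additive, since its roots form an $\Fp$-vector space.
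For a sequence $\varepsilon=(\varepsilon_k)_{k\ge1}$ in $\Fp$, put
\[
\psi_\varepsilon(z)=z+\sum_{k\ge1}\varepsilon_kt^kE_k(z).
\]
This is an additive power series over $\Fp[[t]]$. Its coefficients tend to zero, and it is congruent to $z$ modulo $t$.

\begin{lemma}\label{lem:psi}
Each $\psi_\varepsilon$ maps $\Fp[t]$ to itself. Distinct sequences $\varepsilon$ give distinct maps on $\Fp[t]$.
\end{lemma}

\begin{proof}
If $f\in\Fp[t]$, then $E_k(f)=0$ for $k>\deg f$. So the sum defining $\psi_\varepsilon(f)$ is finite.
If $k$ is the first index with $\varepsilon_k\ne\varepsilon'_k$, then
\[
\psi_\varepsilon(t^k)-\psi_{\varepsilon'}(t^k)=(\varepsilon_k-\varepsilon'_k)\,t^kE_k(t^k)\ne0 .\qedhere
\]
\end{proof}

For a commutative ring $R$, let $J(R)\subseteq\SL_5(R)$ be the group of block matrices
\[
\begin{pmatrix}1&w&z\\0&g&v\\0&0&1\end{pmatrix},
\]
where $g\in\SL_3(R)$, $v$ is a column vector, $w$ is a row vector, and $z\in R$.
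The matrices with $g=1$, $v=0$ and $w=0$ form a central subgroup, which we identify with $R$.

The group $J(\Fp[t])$ is finitely generated. Indeed, $\SL_3(\Fp[t])$ is generated by elementary matrices, and the relation $[e_{ij}(f),e_{jk}(f')]=e_{ik}(ff')$ reduces these to the $e_{ij}(1)$ and $e_{ij}(t)$.
The same relation produces all entries of $v$, $w$ and $z$ once we add the elementary matrices with an entry $1$ in $v$ or $w$.

We can now prove Theorem \ref{C}.

\begin{theorem}\label{thm:nonlinear}
Over every pro-$p$ domain $\Lambda$ of characteristic $p$, there is a $\Lambda$-perfect standard group $G$ of dimension $29$ with no linear subgroup of finite index.
\end{theorem}

\begin{proof}
Choose a nonzero element $t\in\fm$. Since $\Lambda$ is a complete domain, this embeds $\Fp[[t]]$ in $\Lambda$, and each $\psi_\varepsilon$ defines an additive map $\Lambda\to\Lambda$.

\smallskip\noindent
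\textbf{Step 1: The group.}
Define
\[
K_\varepsilon=\{(-\psi_\varepsilon(z),z):z\in\Lambda\},\qquad P_\varepsilon=\bigl(J(\Lambda)\times J(\Lambda)\bigr)/K_\varepsilon ,
\]
where $K_\varepsilon$ lies in the product of the two central subgroups.
The elements of $P_\varepsilon$ are parametrized bijectively by $(g_i,v_i,w_i)_{i=1,2}$ and $\zeta=z_1+\psi_\varepsilon(z_2)$.
By additivity of $\psi_\varepsilon$, the multiplication in these coordinates is
\begin{gather*}
g_i''=g_ig_i',\qquad v_i''=g_iv_i'+v_i,\qquad w_i''=w_i'+w_ig_i',\\
\zeta''=\zeta+\zeta'+w_1v_1'+\psi_\varepsilon(w_2v_2').
\end{gather*}

Let $G_\varepsilon\subseteq P_\varepsilon$ be the kernel of reduction modulo $\fm$. It has finite index.
On $G_\varepsilon$, the equation $\det g_i=1$ expresses one diagonal entry of $g_i-1$ as a power series in the other eight entries.
So $G_\varepsilon$ is $\Lambda$-standard of dimension $2(8+3+3)+1=29$.

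\smallskip\noindent
\textbf{Step 2: Perfectness.}
Modulo $\fm$ we have $\psi_\varepsilon(z)=z$. Hence the Lie algebra of the reduced group law is a quotient of $\mathrm{Lie}(J)\oplus\mathrm{Lie}(J)$.
The Lie algebra of $J$ is perfect over every field: $\mathfrak{sl}_3$ is perfect, the $v$- and $w$-directions are spanned by brackets with $\mathfrak{sl}_3$, and the $z$-direction is a bracket of these two.
Thus $G_\varepsilon$ is $\Lambda$-perfect.

\smallskip\noindent
\textbf{Step 3: Non-linearity.}
The group $\Gamma=J(\Fp[t])\times J(\Fp[t])$ is finitely generated.
By Lemma \ref{lem:psi}, the kernel of $\Gamma\to P_\varepsilon$ is
\[
\Gamma\cap K_\varepsilon=\{(-\psi_\varepsilon(z),z):z\in\Fp[t]\},
\]
and these uncountably many normal subgroups are pairwise distinct.
By Lemma \ref{lem:count}(1), the image of $\Gamma$ in $P_\varepsilon$ is non-linear for all but countably many $\varepsilon$.

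For such an $\varepsilon$ the group $P_\varepsilon$ is not linear. By Lemma \ref{lem:count}(2), neither is any of its subgroups of finite index. Take $G=G_\varepsilon$.
\end{proof}

We end by returning to stacks.

\begin{corollary}
Over every non-archimedean local field $F$, there is a smooth $F$-analytic Artin stack with a point at which it is not locally a quotient by $\GL_d(F)$, or by any closed subgroup of $\GL_d(F)$, for any $d$.
\end{corollary}

\begin{proof}
In characteristic zero, closed subgroups of $\GL_d(F)$ are $p$-adic Lie groups, and Theorem \ref{thm:reductive} applies.
In characteristic $p$, take $X=BG$, with $G$ as in Theorem \ref{thm:nonlinear} for $\Lambda=\cO$.
If $X$ were locally such a quotient, Lemma \ref{lem:lift} would embed a congruence subgroup of $G$ in $\GL_d(F)$.
\end{proof}

\begin{thebibliography}{DDMS99}

\bibitem[AHR20]{AHR} J.~Alper, J.~Hall and D.~Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. 191 (2020).

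\bibitem[AST79]{AST} R.~M.~Asherova, Yu.~F.~Smirnov and V.~N.~Tolstoy, \emph{Description of a class of projection operators for semisimple complex Lie algebras}, Math. Notes 26 (1979).

\bibitem[Bou89]{Bourbaki} N.~Bourbaki, \emph{Lie Groups and Lie Algebras, Chapters 1--3}, Springer, 1989.

\bibitem[CdS04]{CdS} R.~Camina and M.~du Sautoy, \emph{Linearity of $\Z_p[[t]]$-perfect groups}, Geom. Dedicata 107 (2004).

\bibitem[CRZ]{CRZ} M.~Casals-Ruiz and A.~Zozaya, \emph{Linearity of compact $R$-analytic groups}, arXiv preprint.

\bibitem[Cla25]{Clausen} D.~Clausen, \emph{Duality and linearization for $p$-adic Lie groups}, arXiv:2506.18174.

\bibitem[Con84]{Conn} J.~F.~Conn, \emph{Normal forms for analytic Poisson structures}, Ann. of Math. 119 (1984).

\bibitem[Cop77]{Coppersmith} D.~Coppersmith, \emph{A family of Lie algebras not extendible to a family of Lie groups}, Proc. Amer. Math. Soc. 66 (1977).

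\bibitem[DDMS99]{DDMS} J.~D.~Dixon, M.~du Sautoy, A.~Mann and D.~Segal, \emph{Analytic Pro-$p$ Groups}, 2nd ed., Cambridge University Press, 1999.

\bibitem[GS68]{GS} V.~Guillemin and S.~Sternberg, \emph{Remarks on a paper of Hermann}, Trans. Amer. Math. Soc. 130 (1968).

\bibitem[Hal54]{Hall} P.~Hall, \emph{Finiteness conditions for soluble groups}, Proc. London Math. Soc. (3) 4 (1954).

\bibitem[Hum72]{Humphreys} J.~E.~Humphreys, \emph{Introduction to Lie Algebras and Representation Theory}, Springer, 1972.

\bibitem[Jai06]{Jaikin} A.~Jaikin-Zapirain, \emph{On linearity of finitely generated $R$-analytic groups}, Math. Z. 253 (2006).

\bibitem[Kam26]{Kaminski} A.~Kaminski, \emph{Local structure of smooth $p$-adic analytic Artin stacks}, arXiv:2603.00733.

\bibitem[Kus67]{Kush} A.~G.~Kushnirenko, \emph{Linear-equivalent action of a semisimple Lie group in the neighborhood of a stationary point}, Funct. Anal. Appl. 1 (1967).

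\bibitem[LS94]{LS} A.~Lubotzky and A.~Shalev, \emph{On some $\Lambda$-analytic pro-$p$ groups}, Israel J. Math. 85 (1994).

\bibitem[Mol07]{Molev} A.~Molev, \emph{Yangians and Classical Lie Algebras}, Amer. Math. Soc., 2007.

\bibitem[Wei00]{Weinstein} A.~Weinstein, \emph{Linearization problems for Lie algebroids and Lie groupoids}, Lett. Math. Phys. 52 (2000).

\bibitem[Zun03]{Zung03} N.~T.~Zung, \emph{Levi decomposition of analytic Poisson structures and Lie algebroids}, Topology 42 (2003).

\bibitem[Zun06]{Zung06} N.~T.~Zung, \emph{Proper groupoids and momentum maps: linearization, affinity, and convexity}, Ann. Sci. \'Ec. Norm. Sup\'er. 39 (2006).

\end{thebibliography}

\end{document}
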